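\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\n}{\nabla}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Quadratic growth harmonic functions]{The dimension of quadratic growth harmonic functions on K\"ahler manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer Yau's sharp dimension question in degree two for complete K\"ahler manifolds with nonnegative Ricci curvature and Euclidean volume growth. In complex dimension $m$, the harmonic functions of at most quadratic growth form a space of dimension at most $2m^2+3m$, and equality holds only on $\C^m$. The tangent cones at infinity are not assumed to be smooth or unique. The main step is a sharp bound for harmonic $1$-forms of linear growth modulo closed forms, obtained from the heat flow and a weighted Korn identity.
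\end{abstract}

\maketitle

\section{Introduction}

The Liouville theorem of Yau \cite{Yau75} and the gradient estimate of Cheng and Yau \cite{CY} show that harmonic functions on a complete manifold $M^n$ with nonnegative Ricci curvature behave in many ways like those on $\R^n$. Let $r$ be the distance from a fixed point, and let $\Hh_d(M)$ be the space of real harmonic functions with $|u|\le C_u(1+r)^d$. Yau \cite{Yau87} asked whether this space is finite dimensional, which was proved by Colding and Minicozzi \cite{CM} and, in a different way, by Li \cite{Li97}. He also raised the following sharper problem.

\begin{question}\label{q}
Let $M^n$ be complete with $\Ric\ge0$, and let $d$ be a positive integer. Is $\dim\Hh_d(M)\le\dim\Hh_d(\R^n)$?
\end{question}

For $d=1$ the answer is yes, by Li and Tam \cite{LT}. Cheeger, Colding and Minicozzi \cite{CCM} showed that $\dim\Hh_1(M)=n+1$ only when $M=\R^n$. Donnelly \cite{Don} found that the inequality can fail for real $d\in(1,2)$. Recently counterexamples in integer degrees were constructed in \cite{OA1} and, for $n=3$ and all large $d$, in \cite{OA2}. They have Euclidean volume growth, that is,
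\[
\theta:=\lim_{R\to\infty}\frac{\Vol B(p,R)}{\omega_nR^n}>0 .
\]
In the positive direction, Lin, Wang and Xu \cite{LWX} treated three-manifolds with nonnegative sectional curvature and Euclidean volume growth, and Cai and Lai \cite{CL} treated locally conformally flat manifolds.

On K\"ahler manifolds the known sharp bounds concern the space $\Oo_d(M)$ of holomorphic functions of growth order at most $d$, and they require more than a Ricci bound. The inequality $\dim\Oo_d(M)\le\dim\Oo_d(\C^m)$ is due to Ni \cite{Ni04} and Chen, Fu, Yin and Zhu \cite{CFYZ} for nonnegative bisectional curvature, and to Liu \cite{Liu} for nonnegative holomorphic sectional curvature. For $\Ric\ge0$, Wang \cite{Wang} obtained $\dim\Oo_d(M)\le C(m)(1+d)^m$.

Our main theorem settles the first case of Question \ref{q} beyond that of Li and Tam, for K\"ahler manifolds with Euclidean volume growth. To our knowledge it is new even for Ricci-flat metrics.

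\begin{thm}\label{thm:main}
Let $M$ be a complete K\"ahler manifold of complex dimension $m$ with $\Ric\ge0$ and Euclidean volume growth.
\begin{itemize}
\item[(a)] We have $\dim\Hh_2(M)\le 2m^2+3m=\dim\Hh_2(\R^{2m})$.
\item[(b)] If $M$ is not holomorphically isometric to $\C^m$, then $\dim\Hh_2(M)\le2m^2+3m-2$.
\end{itemize}
\end{thm}

The theorem cannot be proved by comparing growth orders one at a time. For $m\ge3$, Stenzel's Ricci-flat metric on the affine quadric \cite{St} has $m+1$ coordinate functions of growth order $\frac m{m-1}<2$, so it carries more subquadratic harmonic functions than $\C^m$. We do not settle the case $d=2$ of Question \ref{q} for general Riemannian manifolds, or for K\"ahler manifolds with $\theta=0$.

Let $\Pp_2(M)\subset\Hh_2(M)$ be the subspace of pluriharmonic functions. The main work is to estimate the quotient.

\begin{thm}\label{thm:forms}
Let $M^n$ be complete, with $\Ric\ge0$ and Euclidean volume growth.
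\begin{itemize}
\item[(a)] If $n\ge3$, the $2$-forms $d\eta$, where $\eta$ is a harmonic $1$-form with $|\eta|\le C_\eta(1+r)$, form a space of dimension at most $n(n-1)/2$.
\item[(b)] If $M$ is K\"ahler and $n=2m$, then $\dim\big(\Hh_2(M)/\Pp_2(M)\big)\le m^2-1$.
\end{itemize}
\end{thm}

Both bounds are attained on Euclidean space. The second is also attained by Calabi's metric on the canonical bundle of $\mathbb{CP}^{m-1}$, by the moment maps of $SU(m)$. It fails without the volume assumption: on the Taub--NUT space, the harmonic polynomials of degree at most two on $\R^3$ pull back to a $9$-dimensional space whose pluriharmonic part has dimension $5$.

The closest earlier results are the following. On a smooth Ricci-flat cone, Cheeger and Tian \cite{CT} described the homogeneous harmonic $1$-forms of low degree. On a smooth Calabi--Yau cone, Hein and Sun \cite{HS} showed that a harmonic function of degree two is the sum of a pluriharmonic function and a Killing potential. On complete manifolds, subquadratic harmonic functions were shown to be pluriharmonic by Conlon and Hein \cite{CH} in the asymptotically conical case, and by Chiu \cite{Chiu} in the Ricci-flat case with Euclidean volume growth.

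Theorem \ref{thm:forms} concerns the borderline growth rate, at which Killing fields appear. Moreover, with only a lower Ricci bound the tangent cones need not be smooth on any open set, and they may vary with the scale. We therefore work on $M$ itself. We measure a harmonic form modulo exact forms, with the heat kernel as weight, and we show that this norm grows at least linearly, up to small errors. If the growth is at most linear, then at most scales the form is close to a Killing field plus an exact form. Treating a stationary form as an ancient solution of the heat equation, so as to compare its growth with the spectrum of a weighted Hodge Laplacian, is a technique used by He and Ou \cite{HO} on K\"ahler Ricci shrinkers. Here Ni's entropy formula \cite{NiE} takes the place of the soliton equation.

For the pluriharmonic part we need the following bound, which requires no volume assumption.

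\begin{prop}\label{prop:hol}
If $M$ is a complete K\"ahler manifold of complex dimension $m$ with $\Ric\ge0$, then $\dim_\C\Oo_2(M)\le\binom{m+2}2$, with equality only for $\C^m$.
\end{prop}

Its proof uses Wronskians, which we estimate by the Pl\"ucker formulas as in the Ahlfors--Weyl theory of holomorphic curves. On compact manifolds, jet filtrations and their determinants were used to bound spaces of sections by Lyu and Zhang \cite{LZ} and by Datar and Seshadri \cite{DS}.

The paper is arranged as follows. In Section 2 we study the growth of harmonic $1$-forms modulo exact forms. In Section 3 we count the resulting approximate Killing fields and prove Theorem \ref{thm:forms}. Section 4 deals with holomorphic functions and ends with the proof of Theorem \ref{thm:main}. All manifolds are connected.

\section{The heat flow and harmonic $1$-forms}

In this section and the next, $M^n$ is complete, $n\ge3$, $\Ric\ge0$ and $\theta>0$. Constants $C$ depend only on $n$ and $\theta$, and subscripts indicate further dependence. Fix $p\in M$, and write $r=d(p,\cdot)$ and $B_R=B(p,R)$. Let $P_t=e^{t\Delta}$, and write the heat kernel measure at $p$ as
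\[
d\nu_t=H(p,\cdot,t)\,dv=(4\pi t)^{-n/2}e^{-f}dv,\qquad f=f_t .
\]
We use four known facts. First, by \cite{LY} and \cite{Ko},
\begin{equation}\label{eq:gauss}
C^{-1}e^{-r^2/3t}\le e^{-f}\le Ce^{-r^2/5t},\qquad t|\n f|^2\le C(1+r^2/t).
\end{equation}
Second, the Harnack inequality of \cite{LY} gives, for $w\ge0$ of polynomial growth,
\begin{equation}\label{eq:harnack}
P_tw\le3^{n/2}e^{r^2/8t}\int w\,d\nu_{3t}.
\end{equation}
Third, $|dP_th|\le\sup|dh|$ for $h\in C_c^\infty(M)$, and we have the Poincar\'e inequality \cite{BGL}
\begin{equation}\label{eq:poincare}
\int k^2d\nu_t\le2t\int|dk|^2d\nu_t\qquad\text{if }\int k\,d\nu_t=0 .
\end{equation}
Fourth, put $\epsilon(t)=\|t\n^2f-\frac12g\|_{L^2(\nu_t)}$. Ni's entropy $\int(t|\n f|^2+f-n)\,d\nu_t$ is bounded by \eqref{eq:gauss}, and its derivative is at most $-2\epsilon(t)^2/t$ by \cite{NiE}. Hence
\begin{equation}\label{eq:entropy}
\int_1^\infty\epsilon(t)^2\,\frac{dt}t<\infty .
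\end{equation}

For a $1$-form $\xi$, write $\n\xi=S_\xi+A_\xi$ for the symmetric and skew parts, so that $|A_\xi|^2=\frac12|d\xi|^2$. Put $\dv_f\xi=\dv\xi-\langle\xi,df\rangle$. If $\xi$ is Lipschitz with compact support, two integrations by parts give the weighted Korn identity
\begin{equation}\label{eq:korn}
\int\big(|A_\xi|^2-|S_\xi|^2+(\dv_f\xi)^2\big)\,d\nu_t=\int(\Ric+\n^2f)(\xi,\xi)\,d\nu_t .
\end{equation}
The same identity holds for the measure $dv$, with $f$ replaced by $0$.

Now let $\eta$ be a harmonic $1$-form, $(dd^*+d^*d)\eta=0$, with $|\eta|\le C_\eta(1+r)$. By the Bochner formula and a cut-off argument, $\fint_{B_R}|\n\eta|^2$ is bounded for $R\ge1$. The harmonic function $d^*\eta$ is then bounded, by the mean value inequality, and hence constant. So $d^*d\eta=0$. Pairing this equation with $\chi^2\zeta$, where $\chi$ is a cut-off function, we get
\begin{equation}\label{eq:cacc}
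\int\chi^2|A_\eta|^2dv\le2\int|d\chi|^2|\zeta|^2dv\qquad\text{whenever }d\zeta=d\eta .
\end{equation}

Define
\[
Q_t(\eta)=\inf_{h\in C_c^\infty(M)}\int|\eta-dh|^2d\nu_t .
\]
By \eqref{eq:poincare} and completeness, the closure of $dC_c^\infty(M)$ in $L^2(\nu_t)$ is $\{dk:k\in W^{1,2}(\nu_t)\}$. Let $\zeta_t=\zeta_t(\eta)$ be the projection of $\eta$ onto the orthogonal complement of this space. It depends linearly on $\eta$, it is smooth by elliptic regularity, and
\[
d\zeta_t=d\eta,\qquad\dv_f\zeta_t=0,\qquad Q_t(\eta)=\int|\zeta_t|^2d\nu_t .
\]
Thus $Q_t$ is a quadratic form in $\eta$, and $Q_t(\eta)>0$ if $d\eta\neq0$. By \eqref{eq:gauss}, $Q_t(\eta)\le C_\eta t$ for $t\ge1$. In the next three lemmas we omit $\eta$ from the notation and write $A=A_\eta$.

\begin{lem}\label{lem:mono}
For $h\in C_c^\infty(M)$ and $\sigma>0$,
\begin{equation}\label{eq:sub}
|\eta-dP_\sigma h|^2+2\int_0^\sigma P_\tau|A|^2\,d\tau\le P_\sigma|\eta-dh|^2 .
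\end{equation}
Consequently, for $0<s<t$,
\begin{equation}\label{eq:mono}
Q_t-Q_s\ge2\int_s^t\!\!\int|A|^2\,d\nu_\tau\,d\tau .
\end{equation}
\end{lem}

\begin{proof}
The form $\xi=\eta-dP_\sigma h$ solves the Hodge heat equation, and $A_\xi=A$. By the Bochner formula,
\[
(\partial_\sigma-\Delta)|\xi|^2=-2|\n\xi|^2-2\Ric(\xi,\xi)\le-2|A|^2 .
\]
Let $\chi\in C_c^\infty(M)$ with $0\le\chi\le1$. Then
\[
|\xi|^2+2\int_0^\sigma P_\tau(\chi|A|^2)\,d\tau-P_\sigma|\eta-dh|^2
\]
is a subsolution of polynomial growth which vanishes at $\sigma=0$. It is nonpositive by the maximum principle, and letting $\chi$ increase to $1$ gives \eqref{eq:sub}.

Now take $\sigma=t-s$ and integrate \eqref{eq:sub} against $\nu_s$. Since $P_\sigma h\in W^{1,2}(\nu_s)$, the first term contributes at least $Q_s$. The semigroup property and the infimum over $h$ give \eqref{eq:mono}.
\end{proof}

The next lemma keeps the mass of $\zeta_t$ from escaping to infinity.

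\begin{lem}\label{lem:tail}
We have $\int(r^2/t)|\zeta_t|^2d\nu_t\le CQ_{3t}$.
\end{lem}

\begin{proof}
Let $h\in C_c^\infty(M)$ and $\xi=\eta-dP_th$. By \eqref{eq:sub}, \eqref{eq:harnack} and \eqref{eq:gauss},
\begin{equation}\label{eq:xi}
\int(1+r^2/t)|\xi|^2d\nu_t\le C\int|\eta-dh|^2d\nu_{3t}.
\end{equation}
Write $\zeta_t=\xi-dk$ with $\int k\,d\nu_t=0$, and let $\|\cdot\|$ be the norm of $L^2(\nu_t)$. Then $\|dk\|\le\|\xi\|$, so $\|k\|\le\sqrt{2t}\,\|\xi\|$ by \eqref{eq:poincare}. Put $\rho=\min(r,L)/\sqrt t$. Since $\zeta_t$ is orthogonal to $d(\rho^2k)$,
\[
\|\rho\zeta_t\|^2=\int\rho^2\langle\zeta_t,\xi\rangle\,d\nu_t+2\int\rho k\langle\zeta_t,d\rho\rangle\,d\nu_t .
\]
Therefore $\|\rho\zeta_t\|\le\|\rho\xi\|+2\sqrt2\,\|\xi\|$. Let $L\to\infty$, apply \eqref{eq:xi}, and take the infimum over $h$.
\end{proof}

\begin{lem}\label{lem:gap}
For each $R\ge2$ there is $\epsilon_R>0$, depending only on $R$, $n$ and $\theta$, such that $\epsilon(t)\le\epsilon_R$ implies
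\[
2t\int|A|^2d\nu_t\ \ge\ Q_t+\frac t2\int_{B_{R\sqrt t}}|S_{\zeta_t}|^2d\nu_t-\frac CR\,Q_{3t}.
\]
\end{lem}

\begin{proof}
If $Q_t=0$, then $\zeta_t=0$ and there is nothing to prove. Otherwise we rescale $g$ and $\eta$ so that $t=1$ and $Q_1=1$. Write $\nu=\nu_1$, $\zeta=\zeta_1$ and $S=S_\zeta$. Let $\chi=\min\{1,(2-r/R)_+\}$ and $\xi=\chi\zeta$.

On $B_{2R}$ the measures $\nu$ and $dv$ are comparable and $|\n f|\le C_R$. Also $\dv\zeta=\langle\zeta,df\rangle$. So \eqref{eq:cacc} and the unweighted Korn identity give $\int(|\xi|^2+|\n\xi|^2)\,dv\le C_R$. By the Sobolev inequality, $\int|\xi|^{2n/(n-2)}dv\le C_R$.

We claim that, if $\epsilon_R$ is small enough, the tensor $E=\n^2f-\frac12g$ satisfies
\begin{equation}\label{eq:error}
\Big|\int E(\xi,\xi)\,d\nu\Big|\le\frac1R .
\end{equation}
For $K\ge1$ put $T=(1-K^2|\xi|^{-2})_+\,\xi\otimes\xi$. Then $|\xi\otimes\xi-T|\le K^2$, so $\xi\otimes\xi-T$ contributes at most $K^2\epsilon_R$ to the integral. The tensor $T$ vanishes where $|\xi|\le K$, and it satisfies $|T|\le|\xi|^2$ and $|\n T|\le4|\xi||\n\xi|$. Integrating the term $\langle\n^2f,T\rangle$ by parts, we find
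\[
\Big|\int\langle E,T\rangle\,d\nu\Big|\le C_R\int_{\{|\xi|>K\}}\big(|\xi|^2+|\xi||\n\xi|\big)\,dv\le C_RK^{-2/(n-2)}.
\]
Choosing first $K$ and then $\epsilon_R$ proves \eqref{eq:error}.

Next apply \eqref{eq:korn} to $\xi$. We have $\dv_f\xi=\langle\zeta,d\chi\rangle$ and
\[
|S_\xi|^2-|A_\xi|^2=\n_i\xi_j\n_j\xi_i=\chi^2(|S|^2-|A|^2)+2\chi\langle\n_\zeta\zeta,d\chi\rangle+\langle\zeta,d\chi\rangle^2 .
\]
Using $\Ric\ge0$ and \eqref{eq:error}, we obtain
\[
\int\chi^2(|A|^2-|S|^2)\,d\nu\ge2\int\chi\langle\n_\zeta\zeta,d\chi\rangle\,d\nu+\frac12\int\chi^2|\zeta|^2d\nu-\frac1R .
\]
The first term on the right is at least $-\frac1R\int\chi^2(|A|^2+|S|^2)\,d\nu-\frac1R$. By Lemma \ref{lem:tail}, $\int\chi^2|\zeta|^2d\nu\ge1-CQ_3/R^2$. Since $Q_3\ge Q_1=1$, it follows that
\[
\Big(1+\frac1R\Big)\int|A|^2d\nu\ge\Big(1-\frac1R\Big)\int_{B_R}|S|^2d\nu+\frac12-\frac CR\,Q_3 ,
\]
which implies the lemma.
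\end{proof}

Without the error terms, Lemmas \ref{lem:mono} and \ref{lem:gap} would give $tQ_t'\ge Q_t$, while $Q_t=O(t)$. So the term involving $S$ has to be small at most scales. We need this simultaneously for a whole space of forms.

\begin{prop}\label{prop:scales}
Let $W$ be a space of harmonic $1$-forms of at most linear growth on which $d$ is injective, and suppose $1\le D=\dim W<\infty$. For every $R\ge e^{8D}$ there are arbitrarily large $t$ such that, for all $\eta\in W$,
\[
Q_{3t}(\eta)\le e^{4D}Q_t(\eta),\qquad t\int_{B_{R\sqrt t}}|S_{\zeta_t(\eta)}|^2d\nu_t\le\frac{CD^2}{\log R}\,Q_t(\eta).
\]
\end{prop}

\begin{proof}
Regard $Q_t$ as a positive definite matrix in a fixed basis of $W$, and let $q(t)=\log\det Q_t$. Then $q$ is nondecreasing and $q(t)\le D\log t+O(1)$ for $t\ge1$. Densities and averages below refer to the measure $dt/t$ on $[1,T]$ as $T\to\infty$. We have
\[
\int_1^T\big(q(3t)-q(t)\big)\frac{dt}t\le D\log3\cdot\log T+O(1).
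\]
Together with \eqref{eq:entropy}, this shows that
\[
G_L=\{t\ge1:\ \epsilon(t)\le\epsilon_R,\ q(3t)-q(t)\le L\}
\]
has lower density at least $1-2D/L$. All eigenvalues of $Q_t^{-1}Q_{3t}$ are at least one, so $Q_{3t}\le e^LQ_t$ for $t\in G_L$.

Let $\Sigma(t)$ be the trace, relative to $Q_t$, of the nonnegative quadratic form $\eta\mapsto t\int_{B_{R\sqrt t}}|S_{\zeta_t(\eta)}|^2d\nu_t$. Take $L=\frac12\log R\ge4D$. We differentiate \eqref{eq:mono}, apply Lemma \ref{lem:gap} and take traces. For almost every $t\in G_L$ this gives
\[
\varphi(t):=tq'(t)-D+\frac{CD}{\sqrt R}\ \ge\ \frac12\Sigma(t)\ \ge\ 0 .
\]
On the other hand, $q'\ge0$ almost everywhere and $\int_1^Tq'dt\le D\log T+O(1)$. Hence the upper average of $\varphi\,1_{G_L}$ is at most
\[
D-D\Big(1-\frac{2D}L\Big)+\frac{CD}{\sqrt R}\le\frac{CD^2}{\log R}.
\]
The subset $G_{4D}\subset G_L$ has lower density at least $\frac12$. It therefore contains arbitrarily large $t$ with $\Sigma(t)\le CD^2/\log R$, and these $t$ have the required properties.
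\end{proof}

\section{Approximate Killing fields and dimension estimates}

We count the forms given by Proposition \ref{prop:scales} by magnifying a small ball that is almost Euclidean. The following lemma ensures that none of them is lost in the process.

\begin{lem}\label{lem:doubling}
For every smooth $1$-form $\zeta$, every $z\in M$, $s>0$ and $L\ge1$,
\[
\fint_{B(z,Ls)}|\zeta|^2\le C_L\Big(\fint_{B(z,s)}|\zeta|^2+s^2\fint_{B(z,2Ls)}|S_\zeta|^2\Big).
\]
\end{lem}

\begin{proof}
Let $y\in B(z,Ls)$ and $x\in B(z,s)$. Let $\gamma$ be a unit speed minimal geodesic from $y$ to $x$, with initial direction $w_{yx}$. Since $\frac d{d\tau}\zeta(\dot\gamma)=S_\zeta(\dot\gamma,\dot\gamma)$,
\begin{equation}\label{eq:geod}
\zeta(w_{yx})^2\le2|\zeta|^2(x)+4Ls\int_\gamma|S_\zeta|^2 .
\end{equation}
Fix $y$ with $\zeta(y)\ne0$. The unit vectors $w\in T_yM$ with $|\zeta(w)|\le\delta|\zeta|(y)$ have measure at most $C\delta$. By Bishop's comparison, the minimal geodesics of length at most $2Ls$ in these directions fill a set of volume at most $C\delta(Ls)^n$. For $\delta=\delta(n,\theta,L)$ small, this is at most half of $\theta\omega_ns^n\le\Vol B(z,s)$. Thus
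\[
\fint_{B(z,s)}\zeta(w_{yx})^2\,dv(x)\ge\frac{\delta^2}2|\zeta|^2(y).
\]
Now average \eqref{eq:geod} over $x$ and $y$, and bound the last term by the segment inequality \cite[Theorem 2.11]{CC96}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Let $W$ and $D$ be as in Proposition \ref{prop:scales}. For (a) we must show $D\le n(n-1)/2$. We shall produce $D$ independent Killing fields on $\R^n$, all orthogonal to one fixed vector.

\emph{Step 1: blowing down.} Apply Proposition \ref{prop:scales} with $R=R_i\to\infty$ to obtain $t_i\to\infty$. Let $M_i=(M,t_i^{-1}g)$, $f_i=f_{t_i}$ and $Z_i=\{\zeta_{t_i}(\eta):\eta\in W\}$. Then $\dim Z_i=D$. We compute in the metric of $M_i$, and consider $\zeta\in Z_i$ with $\int|\zeta|^2d\nu_{t_i}=1$. By Proposition \ref{prop:scales}, Lemma \ref{lem:tail} and \eqref{eq:gauss}, there are $R_0,c>0$ independent of $i$ and $\zeta$ such that
\begin{equation}\label{eq:down}
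\int_{B_{R_0}}|\zeta|^2dv\ge c,\qquad\int_{B_R}|S_\zeta|^2dv\to0\quad\text{for each fixed }R.
\end{equation}
The convergence is uniform in $\zeta$. Moreover $\langle\zeta,df_i\rangle=\dv\zeta=\tr S_\zeta$.

After passing to a subsequence, $(M_i,p)$ converges to a metric cone with vertex $p$ \cite{CC96}. The heat kernels converge as well, so $f_i\to r^2/4+\log\theta$ locally uniformly \cite{Ding,LTW}. Almost every point of the cone is regular \cite{CC97}, so we may choose a point $x$ with $r(x)=1$ and tangent cone $\R^n$. Let $x_i\in M_i$ converge to $x$.

\emph{Step 2: blowing up.} Any blow-up of $r-1$ at $x$ is a $1$-Lipschitz function on $\R^n$ which equals the arclength parameter along a line, so it is linear. For each fixed $s\in(0,1)$, Lemma \ref{lem:doubling} and \eqref{eq:down} bound $\fint_{B(x_i,s)}|\zeta|^2$ from below by a positive constant, uniformly for large $i$. Hence, along a subsequence, we can choose $s_i\to0$ so slowly that the following hold.
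\begin{itemize}
\item[(i)] The manifolds $N_i=s_i^{-1}M_i$, based at $x_i$, converge to $\R^n$.
\item[(ii)] The functions $F_i=(f_i-f_i(x_i))/s_i$ converge locally uniformly to $\langle e,\cdot\rangle$ for some vector $e\neq0$.
\item[(iii)] In $M_i$, uniformly for $\zeta\in Z_i$, we have $s_i^{-n}\int_{B(x_i,1)}|S_\zeta|^2\le o(1)\fint_{B(x_i,s_i)}|\zeta|^2$.
\end{itemize}
From now on we compute in $N_i$, with balls centered at $x_i$. By \eqref{eq:gauss}, the $F_i$ are uniformly Lipschitz on each fixed ball. Choose a basis of $Z_i$ which is orthonormal for $\fint_{B_1}\langle\cdot,\cdot\rangle$, and let $\xi_i$ be any one of its elements. By (iii),
\begin{equation}\label{eq:up}
\int_{B_R}\big(|S_{\xi_i}|^2+\langle\xi_i,dF_i\rangle^2\big)\to0\qquad\text{for each }R.
\end{equation}
By Lemma \ref{lem:doubling} and \eqref{eq:cacc}, $\xi_i$ is bounded in $W^{1,2}(B_R)$, and hence in $L^{2n/(n-2)}(B_R)$, for each $R$.

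\emph{Step 3: the limit.} By \cite{CC96,CC97}, there are harmonic Gromov--Hausdorff approximations $b=(b_1,\dots,b_n)$ to $\R^n$, defined on balls of $N_i$ whose radii tend to infinity, with $|\n b|\le C$ and
\[
\int_{B_R}\Big(|\n^2b|^2+\sum_{j,k}\big|\langle\n b_j,\n b_k\rangle-\delta_{jk}\big|\Big)\to0\qquad\text{for each }R.
\]
The volume measures converge to Lebesgue measure. We take components of tensors with respect to the $\n b_j$, and we define weak limits by testing against $\phi\circ b$ with $\phi\in C_c^\infty(\R^n)$.

The functions $\xi_i(\n b_j)$ are locally bounded in $L^{2n/(n-2)}$, and their gradients are locally bounded in $L^{n/(n-1)}$. By the Rellich theorem for convergent manifolds \cite{Ho}, a subsequence converges strongly in $L^2_{loc}$ to a function $X_j$ on $\R^n$. Since $|\xi_i|^2$ is uniformly integrable and the Gram matrix of the $\n b_j$ tends to the identity in measure, inner products are preserved in the limit. Our basis thus converges to $D$ linearly independent vector fields $X=(X_1,\dots,X_n)$.

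Because $\Delta b_k=0$, integration by parts gives
\begin{align*}
\int\phi(b)\,(\n_{\n b_k}\xi_i)(\n b_j)
&=-\int\xi_i(\n b_j)\,\langle\n(\phi\circ b),\n b_k\rangle-\int\phi(b)\,\n^2b_j(\n b_k,\xi_i)\\
&\longrightarrow-\int_{\R^n}X_j\,\partial_k\phi .
\end{align*}
So the components of $\n\xi_i$ converge weakly to $\partial_kX_j$. By \eqref{eq:up}, $X$ is a Killing field: $X(y)=By+a$ with $B\in\mathfrak{so}(n)$ and $a\in\R^n$. The same integration by parts, with (ii), shows that the components of $dF_i$ converge weakly to those of $e$. Hence \eqref{eq:up} also gives $\langle X,e\rangle\equiv0$, that is,
\begin{equation}\label{eq:constraint}
Be=0,\qquad a\perp e .
\end{equation}
Such pairs $(B,a)$ form a space of dimension $\binom{n-1}2+n-1=\binom n2$. This proves (a).

\emph{Step 4: the K\"ahler case.} If $m=1$, every harmonic function is pluriharmonic, so let $m\ge2$. For $u\in\Hh_2(M)$, the form $d^cu=Jdu$ is harmonic because $J$ commutes with the Hodge Laplacian. It has at most linear growth by \cite{CY}, and it is closed exactly when $u\in\Pp_2(M)$. Let $W$ be the image under $d^c$ of a complement of $\Pp_2(M)$ in $\Hh_2(M)$. We may assume $W\ne0$.

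Each $d\xi_i$ is now of the form $dd^cu$ with $\Delta u=0$. It is therefore $J$-invariant and pointwise orthogonal to the K\"ahler form. The bounded functions $\langle J\n b_j,\n b_k\rangle$ have gradients tending to zero in $L^2_{loc}$. By the Poincar\'e inequality, a subsequence converges strongly to a constant orthogonal complex structure $J_0$ on $\R^{2m}$. Both algebraic conditions on $d\xi_i$ then pass to the weak limit, and they say that $B\in\mathfrak{su}(m)$. With \eqref{eq:constraint} we get $B\in\mathfrak{su}(m-1)$, so
\[
D\le\big((m-1)^2-1\big)+(2m-1)=m^2-1 .
\]
This proves (b).
\end{proof}

\section{Holomorphic functions}

In this section $M$ is a complete noncompact K\"ahler manifold of complex dimension $m$ with $\Ric\ge0$. No volume growth is assumed. (Proposition \ref{prop:hol} is trivial for compact $M$.) We write $T^*$ for the holomorphic cotangent bundle.

Let $W\neq0$ be a finite dimensional space of holomorphic functions. Let $K_j(x)\subset W$ consist of those which vanish to order at least $j$ at $x$. On the complement $U$ of a proper analytic subset, the $K_j$ are holomorphic subbundles of $U\times W$. We call the points of $U$ \emph{general} for $W$. Put $G_j=K_j/K_{j+1}$ and $r_j=\operatorname{rank}G_j$. Taking the leading Taylor term defines an injective map
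\[
\sigma_j:G_j\to S^jT^*.
\]
If $s$ is a local holomorphic section of $K_{j+1}$ and $v\in T^{1,0}$, then differentiating the Taylor expansion with respect to the base point shows that $\partial_vs\in K_j$ and
\begin{equation}\label{eq:derivative}
\sigma_j(\partial_vs)=-\partial_v\big(\sigma_{j+1}(s)\big).
\end{equation}
On the right, $\partial_v$ is the directional derivative of a homogeneous polynomial.

\begin{lem}\label{lem:wronskian}
If $W$ has a basis $u_1,\dots,u_N$ with $|u_k|\le C(1+r)^{d_k}$, $d_k\ge0$, then
\[
\sum_jj\,r_j\le\sum_kd_k .
\]
\end{lem}

\begin{proof}
We first define the Wronskians. Let $n_j=r_0+\dots+r_j$, and let $J^j$ be the bundle of $j$-jets of holomorphic functions. The bundle $\Lambda^{n_j}J^j$ is filtered by total order of vanishing, and its graded pieces are direct sums of bundles $\bigotimes_i\Lambda^{s_i}S^iT^*$. Over $U$, the $n_j$-th exterior power of the jet map $W\to J^j$ takes values in the step of total order $\sum_{i\le j}ir_i$. By continuity it does so over $M$. Projecting to the graded piece and then to the summand with $s_i=r_i$, we obtain a holomorphic section
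\[
T_j\in H^0\Big(M,\ \Lambda^{n_j}W^*\otimes\bigotimes_{i\le j}\Lambda^{r_i}S^iT^*\Big).
\]

Give $W$ a Hermitian inner product and put $\phi_j=\log|T_j|^2$. On $U$ we have
\[
\phi_j=\sum_{i\le j}\log\det(\sigma_i^*\sigma_i).
\]
Since $\Ric\ge0$, the Bochner formula shows that $\log|\tau|^2$ is subharmonic for every holomorphic covariant tensor $\tau\not\equiv0$. The same holds for tensors with values in a fixed Hermitian vector space, so $\phi_j$ is subharmonic on $M$.

Locally on $U$ we can write $T_j=\omega\otimes\tau$. Here $\omega$ is a holomorphic frame of $\det(W/K_{j+1})^*\subset\Lambda^{n_j}W^*$, and $\tau$ is a holomorphic covariant tensor. Let $\II_j$ be the second fundamental form of $K_{j+1}\subset U\times W$. The curvature formula for subbundles gives $\Delta\log|\omega|^2=c|\II_j|^2$ with $c>0$ universal. By \eqref{eq:derivative}, $\II_j$ maps $G_{j+1}$ to $G_j\otimes T^*$ and determines $\sigma_{j+1}$ from $\sigma_j$. We thus have
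\begin{equation}\label{eq:plucker}
\Delta\phi_j\ge c|\II_j|^2\ \text{ as measures on }M,\qquad\|\sigma_{j+1}\|\le C\|\sigma_j\|\,|\II_j|\ \text{ on }U,
\end{equation}
where $C$ is independent of the inner product.

Take the base point $p$ in $U$. For large $R$, use the inner product in which the functions $R^{-d_k}u_k$ are orthonormal. Constants below are independent of $R$. Note that $\phi_j(p)\ge-C\log R$. Let $\rho_j=4^{-j}R$. We claim that
\begin{equation}\label{eq:induction}
\fint_{B_{\rho_j}}\log^+\big(R^j\|\sigma_j\|\big)\le C\log\log R .
\end{equation}
For $j=0$ this holds because $\|\sigma_0\|\le C$ on $B_R$. Suppose it holds up to $j$. The function $\psi_j=\phi_j+2\log R\sum_{i\le j}ir_i$ is subharmonic, and
\[
\psi_j^+\le2\sum_{i\le j}r_i\log^+(R^i\|\sigma_i\|).
\]
By the mean value inequality \cite{SC},
\begin{equation}\label{eq:sup}
m_j:=\sup_{B_{3\rho_j/4}}\psi_j\le C\log\log R .
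\end{equation}
The weak Harnack inequality \cite{SC}, applied to the nonnegative superharmonic function $m_j-\psi_j$, gives
\[
\fint_{B_{\rho_j/2}}(m_j-\psi_j)\le C(m_j-\psi_j(p))\le C\log R .
\]
Now test the first inequality of \eqref{eq:plucker} against a cut-off function supported in $B_{\rho_j/2}$, equal to one on $B_{\rho_{j+1}}$, with Laplacian bounded by $CR^{-2}$ \cite[Theorem 6.33]{CC96}. We get $\fint_{B_{\rho_{j+1}}}R^2|\II_j|^2\le C\log R$. By Jensen's inequality, the average of $\log^+(R|\II_j|)$ over this ball is at most $C\log\log R$. The second inequality of \eqref{eq:plucker} then yields \eqref{eq:induction} for $j+1$.

Finally let $j$ be such that $K_{j+1}=0$ on $U$. Then $n_j=N$, and $\phi_j(p)=\text{const}-2\log R\sum_kd_k$. So \eqref{eq:sup} gives
\[
2\Big(\sum_iir_i-\sum_kd_k\Big)\log R\le C\log\log R,
\]
and we let $R\to\infty$.
\end{proof}

We apply this to $V=\Oo_2(M)$, which is finite dimensional by \cite{CM}. Let $V^k$ be the span of the products of $k$ elements of $V$, so that $\C=V^0\subset V\subset V^2\subset\cdots$. Let $N_k=\dim V^k$. Choose a point $p$ which is general for every $V^k$, and holomorphic coordinates $z$ centered at $p$.

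To a nonzero germ at $p$ we attach the exponent $\alpha\in\mathbb N^m$ of the lexicographically largest monomial in its lowest homogeneous part. Let $\Gamma_k$ be the set of exponents of elements of $V^k$, and let $\Gamma=\Gamma_1$. For $x\in\R^m_{\ge0}$ write $|x|=\sum x_i$, and let $e_1,\dots,e_m$ be the standard basis. Then $\#\Gamma_k=N_k$ and $\Gamma_k+\Gamma_l\subset\Gamma_{k+l}$. Applied to a basis adapted to the filtration by the $V^l$, Lemma \ref{lem:wronskian} gives
\begin{equation}\label{eq:orders}
\sum_{\alpha\in\Gamma_k}|\alpha|\le\sum_{l=1}^k2l(N_l-N_{l-1})=2kN_k-2\sum_{l=0}^{k-1}N_l .
\end{equation}
After a generic linear change of coordinates, $\Gamma$ has two closure properties:
\begin{equation}\label{eq:stable}
\alpha\in\Gamma,\ \alpha_j>0\quad\Longrightarrow\quad\alpha-e_j\in\Gamma\ \text{ and }\ \alpha-e_j+e_i\in\Gamma\ \text{ for }i<j .
\end{equation}
The first follows from \eqref{eq:derivative}. The second is Galligo's theorem on generic initial monomials \cite[Section 15.9]{Eis}, applied in each degree.

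\begin{lem}\label{lem:simplex}
If $\dim V\ge\binom{m+2}2$, then $\Gamma=\{\alpha:|\alpha|\le2\}$, and no nonzero element of $V^2$ vanishes to order $5$ at $p$.
\end{lem}

\begin{proof}
Suppose $\Gamma$ has $m'$ elements of degree one and $c$ elements of degree at least three, and misses $a$ exponents of degree two. For $k=1$, \eqref{eq:orders} reads
\[
\sum_{\alpha\in\Gamma,\ |\alpha|\ge3}(|\alpha|-2)\le m'.
\]
If $m'<m$, then $\Gamma$ involves only $m'$ variables, and $\#\Gamma\le\binom{m'+2}2+m'<\binom{m+2}2$. Hence $m'=m$ and
\[
a\le c\le m .
\]
Moreover, if $c=m$, then $\Gamma$ has no element of degree greater than three.

Let $\Omega$ be the closure of $\bigcup_k\Gamma_k/k$, which is a convex set. Since $\Gamma$ contains $0,e_1,\dots,e_m$, the theorem on Newton--Okounkov bodies \cite[Section 1]{KK} gives $N_k/k^m\to\Vol\Omega$. By \eqref{eq:orders}, at least half of the elements of $\Gamma_k$ satisfy $|\alpha|\le4k$. So this limit is finite and $\Omega$ is compact. In particular $\Gamma_k$ contains all but $o(k^m)$ of the lattice points of $k\Omega$. Dividing \eqref{eq:orders} by $k^{m+1}$ and letting $k\to\infty$, we get
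\begin{equation}\label{eq:bary}
\int_\Omega(|x|-\beta)\,dx\le0,\qquad\beta=\frac{2m}{m+1}.
\end{equation}
Let $\mu(t)$ be the volume of $\Omega\cap\{|x|=t\}$, normalized so that the full simplex $\{|x|=t\}$ has volume $t^{m-1}$. Then \eqref{eq:bary} implies
\begin{equation}\label{eq:test}
\int_\beta^\infty(t-\beta)\mu(t)\,dt\le\int_0^\beta(\beta-t)t^{m-1}dt=\frac{\beta^{m+1}}{m(m+1)}=\int_\beta^2(t-\beta)t^{m-1}dt .
\end{equation}

We show that $c=0$. Assume $c\ge1$, so that $3e_1\in\Gamma$ by \eqref{eq:stable}. Write $\mu(2)=\lambda2^{m-1}$. By convexity, $\mu(t)\ge\lambda t^{m-1}$ on $[0,2]$ and $\mu(t)\ge\lambda2^{m-1}(3-t)^{m-1}$ on $[2,3]$. Since $\int_2^3(t-\beta)(3-t)^{m-1}dt=\frac3{m(m+1)}$, inequality \eqref{eq:test} gives
\[
\lambda\Big(1+\frac34\Big(1+\frac1m\Big)^{m+1}\Big)\le1 .
\]
As $(1+1/m)^{m+1}>e>8/3$, it follows that
\begin{equation}\label{eq:third}
\lambda<\tfrac13 .
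\end{equation}

By \eqref{eq:stable}, the set $I=\{i:2e_i\notin\Gamma\}$ consists of the last $s$ indices for some $s<m$. Also $e_i+e_j\notin\Gamma$ for all $i,j\in I$. We have $s\ge1$, since otherwise $\lambda=1$. The indices $l$ with $e_l+e_m\in\Gamma$ are $1,\dots,v$ for some $0\le v\le m-s$, and $e_l+e_i\in\Gamma$ for all $l\le v$ and all $i$. Counting the missing exponents which involve the index $m$, and those supported in $I\setminus\{m\}$, we find
\begin{equation}\label{eq:missing}
m\ge a\ge(m-v)+\binom s2 .
\end{equation}
Thus either $v\ge s$, or $(s,v)$ is $(2,1)$ or $(1,0)$. In the last two cases equality holds throughout \eqref{eq:missing}. Then $c=m$, and the missing exponents of degree two are exactly those just counted.

\emph{Case 1: $v\ge s$.} The sets $\{1,\dots,s\}$ and $I$ are disjoint. Every $x\in\R^m_{\ge0}$ with $|x|=2$ and $\sum_{i\in I}x_i\le\sum_{l\le s}x_l$ is a convex combination of the points $e_l+e_i$ with $l\le s$, $i\in I$, and the points $2e_j$ with $j\notin I$. By symmetry such $x$ fill half of the simplex. So $\lambda\ge\frac12$, contradicting \eqref{eq:third}.

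\emph{Case 2: $(s,v)=(2,1)$.} Here $m\ge3$. The slice $\Omega\cap\{|x|=2\}$ contains the pyramid with apex $e_1+e_m$ and base $\{|x|=2,\ x_m=0,\ x_{m-1}\le1\}$. So $\lambda\ge\frac12(1-2^{2-m})$, which contradicts \eqref{eq:third} if $m\ge4$. If $m=3$, then by \eqref{eq:stable} the three elements of degree three must be $2e_1+e_i$, $i=1,2,3$. Hence $\mu\ge1$ on $[2,3]$. The left side of \eqref{eq:test} is then at least $1$, while the right side is $27/64$.

\emph{Case 3: $(s,v)=(1,0)$.} Since $c=m\ge2$, we have $2e_1+e_2\in\Gamma$. Then $e_1+e_2\in\Gamma$, which forces $m\ge3$. Let $h_i=\max_\Omega x_i$. The $i$-th coordinate of the centroid of $\Omega$ is at least $h_i/(m+1)$, with equality only if $\Omega$ is a pyramid with base in $\{x_i=0\}$ \cite[\S34]{BF}. We have $h_1\ge3$, $h_m\ge1$, and $h_i\ge2$ for $1<i<m$. These lower bounds add up to $2m$, so by \eqref{eq:bary} all of these inequalities are equalities. In particular $h_2=2$, and $\Omega$ is a pyramid with apex $3e_1$ and base in $\{x_1=0\}$. But then $2e_1+e_2\in\Omega$ implies $3e_2\in\Omega$, a contradiction.

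Therefore $c=0$, so $a=0$ and $\Gamma=\{|\alpha|\le2\}$. The integral of $|x|-\beta$ over the simplex $\{|x|\le2\}\subset\Omega$ is zero, and the integrand is positive on the rest of $\Omega$. By \eqref{eq:bary}, $\Omega$ equals this simplex. Hence $|\alpha|\le4$ on $\Gamma_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hol}]
The inequality follows from Lemma \ref{lem:simplex}. Suppose equality holds. Then every $2$-jet at $p$ is the jet of a unique element of $V$, and every element of $V^2$ which is $O(|z|^5)$ vanishes identically.

Choose $u_{ij}\in V$ with $u_{ij}=z_iz_j+O(|z|^3)$ for $1\le i,j\le m$. Then $u_{ij}u_{kl}-u_{ik}u_{jl}=O(|z|^5)$, so it is zero. The germ $u_{11}$ is a square. This is clear if $m=1$. If $m\ge2$, it follows from $u_{11}u_{22}=u_{12}^2$, because $u_{11}$ and $u_{22}$ are coprime in the factorial ring of germs at $p$. Write $u_{11}=\ell_1^2$ with $\ell_1=z_1+O(|z|^2)$, and put $\ell_i=u_{1i}/\ell_1$. Since $\ell_i^2=u_{ii}$, each $\ell_i$ is holomorphic near $p$. We have $\ell_i=z_i+O(|z|^2)$ and $u_{ij}=\ell_i\ell_j$.

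Next choose $u_{0i}\in V$ with $u_{0i}=\ell_i+O(|z|^3)$. Then $u_{0i}u_{11}-u_{01}u_{1i}=O(|z|^5)$, so $u_{0i}\ell_1=u_{01}\ell_i$. Hence $\ell_0=u_{01}/\ell_1$ is holomorphic near $p$, with $\ell_0(p)=1$ and $u_{0i}=\ell_0\ell_i$. Finally choose $u_{00}\in V$ with $u_{00}=\ell_0^2+O(|z|^3)$. Then $u_{00}u_{11}-u_{01}^2=O(|z|^5)$, so $u_{00}=\ell_0^2$.

The functions $u_{ij}$, $0\le i\le j\le m$, have independent $2$-jets, so they form a basis of $V$. The symmetric matrix $(u_{ij})$ has rank at most one near $p$, and hence on all of $M$. It never vanishes, because $1\in V$. The map $\ell\mapsto\ell\ell^T$ is an unbranched double covering of the symmetric matrices of rank one by $\C^{m+1}\setminus\{0\}$. Thus $\ell_0,\dots,\ell_m$ extend to holomorphic functions on a connected covering $\tilde M\to M$ of degree at most two.

These functions are linearly independent, and they have at most linear growth since $|\ell_i|^2=|u_{ii}|$. Taking real parts of their linear combinations gives $\dim\Hh_1(\tilde M)\ge2m+1$. By \cite{LT,CCM}, $\tilde M$ is isometric to $\R^{2m}$, and hence holomorphically isometric to $\C^m$. An isometric involution of $\C^m$ has a fixed point, so $\tilde M=M$.
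\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $M$ has Euclidean volume growth, $\pi_1(M)$ is finite \cite{An}. So for $u\in\Pp_2(M)$ the closed form $d^cu$ is exact. It has at most linear growth by \cite{CY}, so $u$ is the real part of an element of $\Oo_2(M)$, unique up to an imaginary constant. Therefore $\dim\Pp_2(M)=2\dim_\C\Oo_2(M)-1$. By Theorem \ref{thm:forms}(b) and Proposition \ref{prop:hol},
\[
\dim\Hh_2(M)\le2\dim_\C\Oo_2(M)-1+(m^2-1)\le(m+1)(m+2)+m^2-2=2m^2+3m .
\]
If $M$ is not $\C^m$, then $\dim_\C\Oo_2(M)\le\binom{m+2}2-1$, and the bound drops by two.
\end{proof}

\end{document}
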